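# Soliton resolution and global regularity for equivariant Schrödinger maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $m$-equivariant Schrödinger maps $\mathbb R^{1+2}\to\mathbb S^2$ of arbitrary finite energy. For every $m\ge1$ we prove the soliton resolution conjecture, continuously in time, for both global and blow-up solutions. For $m\ge2$ we prove that every solution is global. As a corollary, degree zero solutions with energy below $8\pi m$ are global and scatter, as conjectured for $m=1$ by Bejenaru, Ionescu, Kenig and Tataru. The main tool is a scale-invariant spacetime bound on the tension field that depends only on the energy. It comes from a Morawetz functional built from the Zakharov–Shabat transmission coefficient in the variable $\log r$.

## 1. Introduction

### 1.1. Setting

The Schrödinger map equation $U_t=U\times\Delta U$, for $U(t):\mathbb R^2\to\mathbb S^2$, conserves the scale-invariant energy $E=\frac12\int|\nabla U|^2dx$. Fix an integer $m\geq1$, and let $\mathbf k=(0,0,1)$ and $R=\mathbf k\times$. The map $U$ is *$m$-equivariant* if
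$$U(t,x)=e^{m\vartheta R}u(t,y),\qquad x=re^{i\vartheta},\quad y=\log r .$$
Write $f'=\partial f=\partial_yf$ and $f_\perp=(f_1,f_2,0)$. The equation becomes
$$e^{2y}u_t=u\times\mathcal Lu,\qquad \mathcal Lf=f''-m^2f_\perp, \tag{1.1}$$
and $E=\pi\|u\|_{\mathcal E}^2$, where
$$\|f\|_{\mathcal E}^2=\int_{\mathbb R}|f'|^2+m^2|f_\perp|^2\,dy.$$
Up to a constant, this is the $\dot H^1(\mathbb R^2)$ seminorm.

A finite energy map tends to $\pm\mathbf k$ as $y\to\pm\infty$. It has degree zero when the two limits agree. Rotation by $\pi$ about the first axis is a symmetry of (1.1), so we may work in the space $\mathcal E$ of finite energy maps $u:\mathbb R\to\mathbb S^2$ with $u(+\infty)=\mathbf k$. Every $u_0\in\mathcal E$ generates a maximal solution $u\in C([0,T);\mathcal E)$, defined as the unique limit of classical solutions (Proposition 2.2).

The nonconstant finite energy stationary solutions are the *bubbles*
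$$Q^{\pm}_{\sigma,\alpha}(y)=e^{\alpha R}\big(\operatorname{sech}m(y-\sigma),\,0,\,\pm\tanh m(y-\sigma)\big).$$
They have energy $4\pi m$ and scale $\lambda=e^\sigma$.

### 1.2. Previous results

Small energy solutions are global, by Chang–Shatah–Uhlenbeck [5] in the equivariant case and by Bejenaru–Ionescu–Kenig–Tataru [1] in general. For $m\ge1$, the known large data results are of three kinds.

*Below one bubble.* Bejenaru–Ionescu–Kenig–Tataru [2] proved global existence and scattering for $m=1$ and $E<4\pi$, and noted that their result extends to other $m$. They conjectured that for degree zero maps the conclusion holds up to energy $8\pi$.

*Near one bubble.* The bubble is asymptotically stable for $m\ge4$ (Gustafson–Kang–Tsai [9]) and $m=3$ (Gustafson–Nakanishi–Tsai [10]). For $m=2$, nearby solutions are global (Bejenaru–Pillai–Tataru [3]). For $m=1$, the bubble is unstable in the energy space and stable in a stronger topology (Bejenaru–Tataru [4]).

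*Special solutions.* For $m=1$, finite time blow-up was constructed by Merle–Raphaël–Rodnianski [18] and Perelman [20]. For $m\ge3$, Yin [24] constructed infinite time towers with any number of bubbles.

Soliton resolution is known for equivariant wave maps [8, 12], for the equivariant harmonic map heat flow [13], and for the equivariant self-dual Chern–Simons–Schrödinger equation in a weighted class [16]. For Schrödinger maps it has remained open; see [24, §1.2].

### 1.3. Results

**Theorem 1 (soliton resolution).** *Let $m\ge1$ and $u_0\in\mathcal E$, and let $u$ be the maximal solution on $[0,T)$. There are an integer $J\ge0$, alternating signs $\iota_j$, continuous functions $\sigma_j(t)=\log\lambda_j(t)$ and $\alpha_j(t)$ defined near $T$, and a radiation term $u_{\rm rad}$ such that, as $t\to T$,*
$$\Big\|u(t)-\sum_{j=1}^JQ^{\iota_j}_{\sigma_j(t),\alpha_j(t)}-u_{\rm rad}(t)\Big\|_{\mathcal E}+\sum_{j=1}^{J-1}\frac{\lambda_j(t)}{\lambda_{j+1}(t)}\longrightarrow0 .$$
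*Moreover $E=4\pi mJ+\pi\|u_{\rm rad}\|^2_{\mathcal E}$, and:*

*(a) If $T=\infty$, then $u_{\rm rad}=(\operatorname{Re}z,\operatorname{Im}z,0)$, where $e^{im\vartheta}z$ is an $\dot H^1(\mathbb R^2)$ solution of the free Schrödinger equation. Each $\lambda_j(t)$ is $o(\sqrt t)$.*

*(b) If $T<\infty$, then $J\ge1$ and $u_{\rm rad}=u^*\in\mathcal E$ is independent of time. Each $\lambda_j(t)$ is $o(\sqrt{T-t})$.*

**Theorem 2 (global regularity).** *If $m\ge2$, then $T=\infty$ for every $u_0\in\mathcal E$. In particular, classical solutions stay smooth for all time.*

**Corollary 3 (threshold).** *Let $m\geq 1$. If $u_0\in\mathcal E$ has degree zero and $E<8\pi m$, then $T=\infty$ and $J=0$. That is, $u$ scatters in $\dot H^1$.*

Theorem 2 is false for $m=1$ by [18, 20]. The threshold in Corollary 3 is sharp for $m\ge3$, by the two-bubble solutions of [24]. Equivariance cannot be dropped from the corollary, since without it there are non-scattering solutions below energy $4\pi$ [25, 26].

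We also prove a universal bound for the Hopf differential $\Phi=|U_{x_1}|^2-|U_{x_2}|^2-2iU_{x_1}\cdot U_{x_2}$. It holds even for solutions that blow up.

**Theorem 4.** *For $m\ge1$, every finite energy solution satisfies $\|\Phi\|_{L^2([0,T)\times\mathbb R^2)}\le C(m,E)$.*

### 1.4. Method

For the heat flow, the energy identity bounds the tension field in $L^2_{t,x}$. Proposition 3.1 is a substitute for that bound.

Without the factor $e^{2y}$, equation (1.1) is the one-dimensional easy-axis Landau–Lifshitz equation, which is gauge equivalent to the cubic NLS [19]. The factor destroys conservation of the transmission coefficient. We show that the time derivative of its phase is nevertheless an explicit quadratic expression that vanishes with the tension. After integration in the spectral parameter, the phase is bounded by the energy and the quadratic expression is coercive.

The use of the transmission coefficient for a priori estimates comes from Killip–Vişan–Zhang [15] and Koch–Tataru [17]. Its use for local smoothing, and the identities (3.2), are as in Harrop-Griffiths–Killip–Vişan [11]. Those papers concern integrable equations. The quadratic part of our functional is a bounded function of the dilation generator, as in Soffer's linear estimates [21].

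Section 4 shows that a smoothed tension field scatters like a free wave. Section 5 deduces Theorem 1 from this by ODE arguments in $y$. Section 6 proves Theorem 2 by showing that, for $m\geq2$, shrinking a bubble to scale zero in finite time would violate Proposition 3.1.

**Conventions.** Implicit constants depend only on $m$ and an upper bound for $E$. Unlabelled norms and integrals are over $\mathbb R$ with measure $dy$, while $L^p_x=L^p(\mathbb R^2)$. A dot denotes $\partial_t$. We fix a smooth nondecreasing $\eta$ with $\eta=0$ on $(-\infty,0]$ and $\eta=1$ on $[1,\infty)$.

## 2. Frames and local theory

### 2.1. The parallel frame

We use the gauge of [5, 4, 2]. For $u\in\mathcal E$, let $\mathbf e$ be a unit tangent field along $u$ with $\mathbf e'=-(\mathbf e\cdot u')u$. Since $|\mathbf e_\perp'|\le|u'||u_\perp|\in L^1$ and $\mathbf e\perp u$, it has a limit at $+\infty$. We normalize this limit to be $(1,0,0)$.

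For a vector field $V$, put $[V]=V\cdot\mathbf e+iV\cdot(u\times\mathbf e)$. Define
$$\chi=[u'],\qquad \phi=m[\mathbf k],\qquad a=mu_3,\qquad \mathcal T=[\mathcal Lu].$$
Thus $\mathcal T$ represents $r^2$ times the tension field. From $[V]'=[V']-(V\cdot u)\chi$ we get
$$\phi'=-a\chi,\qquad a'=\operatorname{Re}(\chi\bar\phi),\qquad a^2+|\phi|^2=m^2,\qquad \mathcal T=\chi'+a\phi. \tag{2.1}$$
Also $E=\pi\int|\chi|^2+|\phi|^2$. Set
$$q^\pm=\chi\pm\phi,\qquad H=q^+\overline{q^-}.$$
Then $(\partial\pm a)q^\pm=\mathcal T$, $\ 4a'=|q^+|^2-|q^-|^2$, and $|H|=r^2|\Phi|$.

**Lemma 2.1.** *The map $u\mapsto(\chi,\phi)$ is a homeomorphism of $\mathcal E$ onto a closed subset of $L^2\times L^2$. Convergence in $\mathcal E$ implies uniform convergence of $u$ and $\mathbf e$.*

*Proof.* Suppose that $u_n$ converges in $\mathcal E$, or that $(\chi_n,\phi_n)$ converges in $L^2$. In either case $|\chi_n||\phi_n|$ converges in $L^1$. Since $|u_3'|+|\mathbf e'_\perp|\lesssim|\chi||\phi|$, the limits of $(u_n,\mathbf e_n)$ at $\pm\infty$ are attained uniformly in $n$. By Arzelà–Ascoli, this sequence is precompact in $L^\infty$.

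Every limit point solves the limiting linear ODE for the frame, with the prescribed value at $+\infty$. That ODE preserves lengths, so the limit point is unique. The claims now follow from $u'=\operatorname{Re}\chi\,\mathbf e+\operatorname{Im}\chi\,u\times\mathbf e$ and $|\phi|=m|u_\perp|$. ∎

### 2.2. Solutions

Call a solution *classical* if $U-\mathbf k\in C_tH^k_x$ for all $k$. We use the following local theory ([22]; see [7, §1.3]). Data with $U_0-\mathbf k\in\bigcap_kH^k$ generate a unique maximal classical solution, which conserves energy. If its lifespan is finite, then $\int\|\nabla U\|^2_{L^\infty_x}dt=\infty$.

For a classical solution, put $\tau=e^{-2y}\mathcal T$ and $A=\mathbf e_t\cdot(u\times\mathbf e)$. Then $[u_t]=i\tau$ and $\tau\in C_tH^1$. The standard gauge equations ([4, §3], [2, §2]) read
$$\chi_t=i\tau'-iA\chi,\quad \phi_t=-ia\tau-iA\phi,\quad a_t=\operatorname{Re}(i\tau\bar\phi),\quad A'=-\operatorname{Re}(\chi\bar\tau), \tag{2.2}$$
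with $A(t,+\infty)=0$. Since $(\operatorname{Re}H)'=2\operatorname{Re}(\chi\bar{\mathcal T})$,
$$A=-\tfrac12e^{-2y}\operatorname{Re}H+\int_y^\infty e^{-2s}\operatorname{Re}H\,ds,\qquad\text{so}\quad \|A\|_{L^2_x}\lesssim\|e^{-y}H\|_2. \tag{2.3}$$

**Proposition 2.2.** *Each $u_0\in\mathcal E$ generates a maximal solution $u\in C([0,T);\mathcal E)$ of (1.1), which is the maximal classical solution if the data are classical. If classical data converge to $u_0$ in $\mathcal E$, their solutions converge to $u$ in $C([0,t_1];\mathcal E)$ for every $t_1<T$. If $T<\infty$, then $u(t)$ has no limit in $\mathcal E$ as $t\to T$.*

*Proof.* We argue as in [2]. Let $a_0=a(-\infty)$ and $\ell_\pm=1\pm a_0$. By (2.2), the functions $\psi^\pm=e^{i\ell_\pm\vartheta}r^{-1}q^\pm$ of a classical solution satisfy
$$(i\partial_t+\Delta)\psi^\pm=V^\pm\psi^\pm,\qquad V^\pm=A+r^{-2}\big((1\pm a)^2-\ell_\pm^2\mp a'\big).$$
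Regard this as a closed system for $\psi=(\psi^+,\psi^-)$, with $A$ given by (2.3) and $a=a_0+\frac14\int_{-\infty}^y(|q^+|^2-|q^-|^2)$. On bounded subsets of $L^2_x$, Hardy's inequality gives
$$\|V^\pm(\psi)-V^\pm(\tilde\psi)\|_{L^2_x}\lesssim(\|\psi\|_{L^4_x}+\|\tilde\psi\|_{L^4_x})\|\psi-\tilde\psi\|_{L^4_x}.$$
The usual contraction argument for the two-dimensional cubic NLS therefore applies. It gives a unique maximal solution in $C_tL^2_x\cap L^4_{t,\rm loc}L^4_x$, continuous dependence on compact time intervals, and a lifespan that is bounded below on compact sets of data.

Tao's estimate [23] bounds a Schrödinger solution in $L^2_tL^\infty_rL^2_\vartheta$ by its data in $L^2_x$ and its forcing in $L^{4/3}_{t,x}$. Since $|\psi^\pm|$ is radial, $\psi\in L^2_{t,\rm loc}L^\infty_x$. Hence a classical solution persists as long as $\psi$ does.

Smooth profiles that are constant near $\pm\infty$ are dense in $\mathcal E$. Lemma 2.1 now gives all the assertions. ∎

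All solutions satisfy $e^{2y}u_t\in C_tH^{-1}$. The formulas for time derivatives of functionals in Sections 5 and 6 extend from classical solutions to all solutions by passing to the limit in their integrated form.

### 2.3. The smoothed tension

Let $\mathcal K=(2+\partial)^{-1}$, which is convolution with $e^{-2y}1_{y>0}$. Define
$$g=\mathcal K(2\chi-a\phi),\qquad h=\chi-g,\qquad g^\pm=g\pm\phi=q^\pm-h .$$
Then $\|h\|_2+\|g\|_{H^1}+\|\phi\|_{H^1}\lesssim1$, and $h\in L^2$ depends continuously on $u\in\mathcal E$. By (2.1),
$$\mathcal T=(2+\partial)h,\qquad g'=2h-a\phi,\qquad\phi'=-a(g+h), \tag{2.4}$$
$$(g^\pm)'=\mp ag^\pm+(2\mp a)h. \tag{2.5}$$
The central quantity of the paper is
$$d(t)=\|e^{-y}h(t)\|_2\in[0,\infty].$$
The measure $d(t)^2dt$ is scale invariant.

**Lemma 2.3.** *We have*
$$\|e^{-y}g^+\overline{g^-}\|_{L^2\cap L^\infty}+\|e^{-y}(H-|h|^2)\|_2\lesssim d, \tag{2.6}$$
*and, for $f\in H^1(\mathbb R;\mathbb R^3)$,*
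$$\Big|\int f\cdot u_t\,e^{2y}dy\Big|\lesssim\|e^yf\|_{H^1}\|e^{-y}h\|_{L^2(\operatorname{supp}f)}. \tag{2.7}$$

*Proof.* By (2.5), $(g^+\overline{g^-})'=(2-a)h\overline{g^-}+(2+a)g^+\bar h$. Hence $\|e^{-y}(g^+\overline{g^-})'\|_1\lesssim d$. Integrating from $-\infty$ and using Young's inequality gives the first bound in (2.6). The second follows from $H=g^+\overline{g^-}+|h|^2+O(|h|)$.

The integral in (2.7) equals $\operatorname{Re}\int ie^{-y}h\,\overline{(3-\partial)[e^yf]}$, and $\|[V]\|_{H^1}\lesssim\|V\|_{H^1}$. ∎

## 3. The a priori estimate

**Proposition 3.1.** *Every solution satisfies $\int_0^Td(t)^2dt\lesssim1$.*

*Proof.* By Fatou's lemma we may assume that the solution is classical. Write $q=q^+$. Then $q\in C^1_tL^2$, $\|q\|_2\lesssim1$, and
$$q'=\mathcal T-aq,\qquad q_t=i(\tau'-a\tau)-iAq. \tag{3.1}$$
Let $\kappa\ge\kappa_0$, where $\kappa_0=\kappa_0(m,E)$ is large. All constants below are uniform in $\kappa$.

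**Step 1: the functional.** The operators $(\kappa\pm\partial)^{-1}$ have norm $O(\kappa^{-1/2})$ from $L^2$ to $L^\infty$ and from $L^1$ to $L^2$. By contraction in the unit ball of $L^\infty$, the Riccati equations
$$(\kappa+\partial)w=\tfrac12(q+\bar qw^2),\qquad(\kappa-\partial)\tilde w=\tfrac12(\bar q+q\tilde w^2)$$
have solutions $w,\tilde w\in H^1$ of size $O(\kappa^{-1/2})$ in $L^\infty$. They depend smoothly on $q\in L^2$. Put
$$\beta=\frac{2w}{1-w\tilde w},\qquad\gamma=\frac{2\tilde w}{1-w\tilde w},\qquad n=\frac{1+w\tilde w}{1-w\tilde w}.$$
From $(w\tilde w)'=\frac12(q\tilde w-\bar qw)(1-w\tilde w)$ we obtain
$$(\kappa+\partial)\beta=nq,\quad(\kappa-\partial)\gamma=n\bar q,\quad 2n'=q\gamma-\bar q\beta,\quad n^2=1+\beta\gamma. \tag{3.2}$$
Define
$$\mathcal A_\kappa=2\int\bar qw,\qquad M_\kappa=-\operatorname{Im}\mathcal A_\kappa .$$
The equation for $w$ gives $\mathcal A_\kappa=\int\bar q(\kappa+\partial)^{-1}q+O(\kappa^{-2})$. With the unitary Fourier transform in $y$,
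$$M_\kappa=\int\frac{\xi\,|\hat q(\xi)|^2}{\kappa^2+\xi^2}d\xi+O(\kappa^{-2}),\qquad\text{so}\quad\int_{\kappa_0}^\infty|M_\kappa(t)|\,d\kappa\lesssim1. \tag{3.3}$$

**Step 2: its time derivative.** Differentiate the equation for $w$ in $t$. Using $n=1+w\gamma$ and (3.2), we find
$$(\gamma w_t)'=-\bar qw_t+\tfrac12\gamma(q_t+w^2\bar q_t).$$
Since $2w+\gamma w^2=\beta$, it follows that $\dot{\mathcal A}_\kappa=\int\gamma q_t+\beta\bar q_t$. Now insert (3.1). The terms containing $A$ contribute
$$-2i\int An'=2i\int A'(n-1)=-i\int(\chi\bar\tau+\bar\chi\tau)(n-1).$$
Integrating the other terms by parts and using (3.2) gives
$$\dot{\mathcal A}_\kappa=i\int e^{-2y}(\bar{\mathcal T}B+\mathcal T\tilde B), \tag{3.4}$$
where
$$B=q+(n-1)\phi-(\kappa-a)\beta,\qquad\tilde B=\bar q+(n-1)\bar\phi-(\kappa+a)\gamma .$$

**Step 3: the flux identity.** Let $\mu=\kappa^2-m^2$, and set
$$X=(\kappa+a)q-\mu\beta,\qquad Y=(\kappa-a)\bar q-\mu\gamma,$$
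$$Z=\operatorname{Re}(q\bar\phi)-\mu(n-1),\qquad p=\operatorname{Im}(q\bar\phi).$$
By (2.1) and (3.1),
$$\kappa^2-a^2=\mu+|\phi|^2,\qquad a'+|\phi|^2=\operatorname{Re}(q\bar\phi),\qquad(q\bar\phi)'=\mathcal T\bar\phi-a|q|^2 .$$
Together with (3.2), these give
$$(\kappa+\partial)X=(\kappa+a)\mathcal T+qZ,\qquad(\kappa-\partial)Y=-(\kappa-a)\bar{\mathcal T}+\bar qZ, \tag{3.5}$$
$$Z'=\operatorname{Re}(\mathcal T\bar\phi)+\tfrac12(qY-\bar qX),\qquad p'=\operatorname{Im}(\mathcal T\bar\phi).$$
Therefore
$$(XY-Z^2-p^2)'=\bar{\mathcal T}\big((\kappa-a)X-\phi(Z+ip)\big)+\mathcal T\big((\kappa+a)Y-\bar\phi(Z-ip)\big).$$
We have $Z+ip=q\bar\phi-\mu(n-1)$ and $Z-ip=\bar q\phi-\mu(n-1)$. So the two coefficients on the right are exactly $\mu B$ and $\mu\tilde B$.

For a classical solution, $q$ and $\phi$ are $O(e^y)$ as $y\to-\infty$. Hence so are $\beta$ and $\gamma$, and $Z,p=O(e^{2y})$ there. Also $e^{-y}\mathcal T\in L^2$. By (3.5), all four functions $X,Y,Z,p$ lie in $e^yL^2$. We may therefore integrate by parts in (3.4) to obtain
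$$\boxed{\ \dot M_\kappa=\frac2{\mu}\operatorname{Re}\int e^{-2y}\big(Z^2+p^2-XY\big)\,dy.\ } \tag{3.6}$$

**Step 4: a lower bound.** Put
$$\theta=e^{-y}\mathcal T,\qquad N_\kappa^2=\int\frac{|\hat\theta(\xi)|^2}{\kappa^2+\xi^2}d\xi,\qquad\mathcal Z=\|e^{-y}Z\|_2.$$
We have $\|a\|_\infty+\|a'\|_2\lesssim1$. So multiplication by $a$ is bounded, uniformly in $\kappa$, for the norm $\kappa\|f\|_2+\|f'\|_2$, and hence for its dual. Then (3.5) gives
$$\begin{aligned}e^{-y}X&=\kappa(\kappa+1+\partial)^{-1}\theta+O_{L^2}(N_\kappa+\kappa^{-1/2}\mathcal Z),\\ e^{-y}Y&=-\kappa(\kappa-1-\partial)^{-1}\bar\theta+O_{L^2}(N_\kappa+\kappa^{-1/2}\mathcal Z).\end{aligned} \tag{3.7}$$
The leading terms have norm $O(\kappa N_\kappa)$.

Next we show that $Z$ is almost real. By definition,
$$(\kappa-a)X-(\kappa+a)\bar Y=\mu(\kappa+a)\bar\gamma-\mu(\kappa-a)\beta .$$
Multiply by $\gamma$ and take imaginary parts. This gives $\mu|\operatorname{Im}(\beta\gamma)|\lesssim|\gamma|(|X|+|Y|)$. Since $n^2=1+\beta\gamma$ and $\operatorname{Re}n\ge\frac12$,
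$$|\operatorname{Im}Z|=\mu|\operatorname{Im}n|\lesssim\kappa^{-1/2}(|X|+|Y|).$$
Now $\operatorname{Re}Z^2=|Z|^2-2(\operatorname{Im}Z)^2$. By (3.7) and Plancherel's theorem,
$$\operatorname{Re}\int e^{-2y}(Z^2-XY)\ge\kappa^2\operatorname{Re}\int\frac{|\hat\theta|^2d\xi}{(\kappa+i\xi)^2-1}+\mathcal Z^2-C\big(\kappa N_\kappa^2+\kappa^{1/2}N_\kappa\mathcal Z+\kappa^{-1}\mathcal Z^2\big).$$
For large $\kappa_0$, the term $\mathcal Z^2$ absorbs the errors containing $\mathcal Z$, at the cost of another $C\kappa N_\kappa^2$. Replacing $\kappa^2/\mu$ by $1$, and $(\kappa+i\xi)^2-1$ by $(\kappa+i\xi)^2$, changes the resulting bound for $\dot M_\kappa$ by $O(\kappa^{-2}N_\kappa^2)$. Finally, $p$ is real and
$$\operatorname{Re}\frac1{(\kappa+i\xi)^2}=-\partial_\kappa\frac{\kappa}{\kappa^2+\xi^2}.$$
We conclude that
$$\dot M_\kappa\ge-2\partial_\kappa(\kappa N_\kappa^2)-C\kappa^{-1}N_\kappa^2. \tag{3.8}$$

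**Step 5: integration in $t$ and $\kappa$.** Fix $t_1<T$ and let $G(\kappa)=\kappa\int_0^{t_1}N_\kappa^2dt$. Since $\theta\in C([0,t_1];L^2)$, we have $G(\kappa)\to0$ as $\kappa\to\infty$. By (3.8),
$$-2\partial_\kappa G\le|M_\kappa(t_1)|+|M_\kappa(0)|+C\kappa^{-2}G .$$
Gronwall's inequality from $\kappa=\infty$, together with (3.3), gives $G(\kappa_0)\lesssim1$. Since $e^{-y}h=(3+\partial)^{-1}\theta$, we have $d\lesssim N_{\kappa_0}$. Let $t_1\to T$. ∎

## 4. The smoothed tension scatters

Let $\ell=m+1$ and define
$$\Psi(t,x)=e^{i\ell\vartheta}r^{-1}h(t,\log r).$$
Then $\|\Psi\|_{L^2_x}=\sqrt{2\pi}\|h\|_2\lesssim1$ and $\|r^{-1}\Psi\|_{L^2_x}=\sqrt{2\pi}\,d$.

**Proposition 4.1.** *We have $\|\Psi\|_{L^4([0,T)\times\mathbb R^2)}\lesssim1$, and $e^{-it\Delta}\Psi(t)$ converges in $L^2_x$ as $t\to T$.*

*Proof.* **Linear estimates.** For $F=e^{i\ell\vartheta}f(r)$,
$$\|e^{it\Delta}F\|_{L^4_{t,x}}+\|r^{-1}e^{it\Delta}F\|_{L^2_{t,x}}+\|r^{1/2}e^{it\Delta}F\|_{L^4_tL^\infty_x}\lesssim\|F\|_{L^2_x}. \tag{4.1}$$
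The first bound is Strichartz's. The second follows from the Hankel transform and Plancherel's theorem in $t$, because $\int_0^\infty J_\ell(s)^2\,ds/s<\infty$. For the third (compare [14]), the radial kernel of $e^{it\Delta}$ on these functions has modulus $|2t|^{-1}|J_\ell(rs/2t)|\lesssim(|t|rs)^{-1/2}$. The bound follows by the $TT^*$ argument and the Hardy–Littlewood–Sobolev inequality.

**The equation for $\Psi$.** Suppose first that $u$ is classical. Then $e^{-2y}h=(4+\partial)^{-1}\tau\in C_tH^2$, so $\Psi\in C_tH^2_x$. By (2.1) and (2.2),
$$\mathcal T_t=i\tau''-ia^2\tau+\phi\operatorname{Re}(i\tau\bar\phi)-i(A\chi)'-iaA\phi .$$
Apply $\mathcal K$, and use
$$\mathcal K\partial^2=\partial-2+4\mathcal K,\qquad(\partial-2)\tau=e^{-2y}\big((\partial-1)^2-9\big)h.$$
Since $\Delta\Psi=e^{i\ell\vartheta}r^{-3}((\partial-1)^2-\ell^2)h$, we obtain $(\partial_t-i\Delta)\Psi=F_1+F_2$. Here $F_k=e^{i\ell\vartheta}r^{-1}f_k$ and
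$$f_1=-i\mathcal K\partial(Ah),$$
$$f_2=i(\ell^2-9)e^{-2y}h+\mathcal K\big(i(4-a^2)\tau+\phi\operatorname{Re}(i\tau\bar\phi)\big)-i\mathcal K(aA\phi)-i\mathcal K\partial(Ag).$$

The operators $\mathcal K$ and $\mathcal K\partial=1-2\mathcal K$ are bounded on $e^{-by}L^p(dy)$ for $b<2$. For the terms containing $\tau$, note that $e^y\mathcal K=(1+\partial)^{-1}e^y$ and $\|e^y\tau\|_{H^{-1}}\lesssim d$. Also, multiplication by $a$, $\phi$ or $\bar\phi$ is bounded on $H^{-1}$. Hence, at each time,
$$\|F_1\|_{L^{4/3}_x}\lesssim\|A\|_{L^2_x}\|\Psi\|_{L^4_x},\qquad\|rF_2\|_{L^2_x}\lesssim d+\|A\|_{L^2_x}. \tag{4.2}$$
By (2.3) and (2.6),
$$\|A\|_{L^2_x}\lesssim\|e^{-y}H\|_2\lesssim d+\|\Psi\|_{L^4_x}^2. \tag{4.3}$$

**Bootstrap.** Let $I$ be a compact interval with $\|d\|_{L^2(I)}\le\epsilon\le1$, and let $S=\|\Psi\|_{L^4(I\times\mathbb R^2)}$. By (4.1), duality and the Christ–Kiselev lemma [6], on $I$ we have
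$$\|r^{1/2}\Psi\|_{L^4_tL^\infty_x}\lesssim1+\|F_1\|_{L^{4/3}_{t,x}}+\|rF_2\|_{L^2_{t,x}}\lesssim1+S^3 .$$
Hölder's inequality gives
$$S^4\le\|r^{-1}\Psi\|_{L^2_{t,x}}\|r^{1/2}\Psi\|^2_{L^4_tL^\infty_x}\|\Psi\|_{L^\infty_tL^2_x}\lesssim\epsilon(1+S^6).$$
For small $\epsilon=\epsilon(m,E)$, a continuity argument yields $S\le1$. By Proposition 3.1, any compact subinterval of $[0,T)$ is a union of $O(1)$ such intervals. This proves the $L^4$ bound.

By (4.2) and (4.3), we now have $\|F_1\|_{L^{4/3}_{t,x}}+\|rF_2\|_{L^2_{t,x}}\lesssim1$ on $[0,T)$. The duals of (4.1) then give, for any increasing sequence $t_k$ in $[0,T)$,
$$\sum_k\|e^{-it_{k+1}\Delta}\Psi(t_{k+1})-e^{-it_k\Delta}\Psi(t_k)\|^2_{L^2_x}\lesssim1 .$$
This bound and the $L^4$ bound pass to limits of classical solutions. The last display implies the asserted convergence. ∎

**Proof of Theorem 4.** We have $\|\Phi\|_{L^2_x}=\sqrt{2\pi}\|e^{-y}H\|_2\lesssim d+\|\Psi\|^2_{L^4_x}$ by (2.6). Apply Propositions 3.1 and 4.1. ∎

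## 5. Soliton resolution

### 5.1. The interior region

**Lemma 5.1.** *Let $u_n\in\mathcal E$ have bounded energy. Suppose that $\|h_n\|_{L^2(y<s_n)}\to0$ and $u_{n\perp}(s_n)\to0$. Along a subsequence there are $J\geq0$ bubbles $Q_n^j=Q^{\iota_j}_{\sigma^j_n,\alpha^j}$ with alternating signs such that*
$$\sigma_n^{j+1}-\sigma_n^j\to\infty,\qquad s_n-\sigma^j_n\to\infty,\qquad\Big\|u_n-\sum_jQ^j_n\Big\|_{\mathcal E(y<s_n)}\to0 .$$
*Moreover $u_n(\cdot+\sigma_n^j)\to Q^{\iota_j}_{0,\alpha^j}$ and $|g_n^{\iota_j}(\cdot+\sigma_n^j)|\to2m\operatorname{sech}my$ locally uniformly.*

*Proof.* Translate so that $s_n=0$, and let $y_n\to-\infty$. The translates of $u_n,\mathbf e_n,g_n,\phi_n$ by $y_n$ are bounded in $H^1_{\rm loc}$, so a subsequence converges locally uniformly. Since $\chi_n=g_n+h_n$, the translates of $u_n$ converge strongly in $H^1_{\rm loc}$.

In the limit, $g^\pm=q^\pm$ and $(q^\pm)'=\mp aq^\pm$. The product $q^+\overline{q^-}$ is constant and integrable, hence zero. By ODE uniqueness, one of $q^\pm$ vanishes identically. This means that $u'=\pm m(\mathbf k-u_3u)$, so the limit is a pole or a bubble.

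The same argument applies on $(-\infty,0]$ without translation. There the limit is a pole, because $u_\perp(0)=0$.

Select bubbles successively, with centres $\sigma_n^j\to-\infty$ whose mutual distances diverge. Each carries energy $4\pi m$, so the process stops. Let $\Omega_{n,K}$ be $(-\infty,0]$ with the $K$-neighbourhoods of the centres removed. By maximality,
$$\lim_{K\to\infty}\limsup_{n\to\infty}\ \sup_{\Omega_{n,K}}|u_{n\perp}|=0.$$
So for large $K$ and $n$, on each component of $\Omega_{n,K}$ the function $a_n$ has constant sign and $|a_n|\ge\frac12$. In particular the signs $\iota_j$ alternate.

By (2.4),
$$\big(\operatorname{Re}\bar\phi g\big)'=-a(|g|^2+|\phi|^2)+\operatorname{Re}\big(h(2\bar\phi-a\bar g)\big).$$
Integrating over each component gives
$$\int_{\Omega_{n,K}}|\chi_n|^2+|\phi_n|^2\lesssim\sup_{\Omega_{n,K}}|u_{n\perp}|+\|h_n\|_{L^2(y<0)} .$$
Let $n\to\infty$ and then $K\to\infty$. ∎

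### 5.2. The exterior region

Define $P_s(t)=\int\eta(y-s)(m-a)\,dy$. This is finite and nonnegative. By (2.7) with $f=\eta(y-s)e^{-2y}\mathbf k$,
$$|P_s(t_2)-P_s(t_1)|\lesssim e^{-s}|t_2-t_1|^{1/2}\|d\|_{L^2(t_1,t_2)}. \tag{5.1}$$

**Lemma 5.2.** *Suppose that $P_{s_n}(t_n)\to0$ and $K_n\to\infty$. Then, at time $t_n$ and on $\{y>s_n+K_n\}$,*
$$\|\phi\|_{L^2}+\|g\|_{L^2}+\|u-\mathbf k\|_{L^\infty}+\|\mathbf e-(1,0,0)\|_{L^\infty}\to0 .$$

*Proof.* Work first on $\{y>s_n+1\}$. Since $|\phi|^2\le2m(m-a)$, we have $\phi\to0$ in $L^2$. Since $a'$ is bounded in $L^2$, we have $a\to m$ uniformly. The claim for $\mathbf e$ follows from $|\mathbf e_\perp'|\le|\chi||\phi|$. Finally,
$$(2+\partial)\big(g+\tfrac2m\phi\big)=\tfrac2m(m-a)\chi+\big(\tfrac4m-a\big)\phi ,$$
and the right side tends to zero in $L^2(y>s_n+1)$. Integrate from $s_n+1$, using that $g$ and $\phi$ are bounded. ∎

### 5.3. Proof of Theorem 1

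We first find $u_{\rm rad}$ and $s(t)$ such that, as $t\to T$,
$$\|u-u_{\rm rad}\|_{\mathcal E(y>s)}+\|u_{\rm rad}\|_{\mathcal E(y<s)}+\|h\|_{L^2(y<s)}+|u_\perp(t,s)|\to0. \tag{5.2}$$

**The case $T=\infty$.** Write $\lim e^{-it\Delta}\Psi(t)=e^{i\ell\vartheta}r^{-1}h_+$, and let $z_+=(\partial-m)^{-1}h_+\in H^1(\mathbb R)$. Define $z(t)$ by $e^{im\vartheta}z(t)=e^{it\Delta}(e^{im\vartheta}z_+)$. We have
$$(\partial_{x_1}+i\partial_{x_2})(e^{im\vartheta}z)=e^{i\ell\vartheta}r^{-1}(z'-mz),$$
so $\|z'-mz-h\|_2\to0$.

Put $s(t)=\frac12\log t$. The dispersive estimate and density of Schwartz data give $\|z(t)\|_2\to0$ and $\|\Psi(t)\|_{L^2(r<\sqrt t)}\to0$. Hence
$$\|z\|_2+\|z'-h\|_2+\|h\|_{L^2(y<s(t))}\to0 .$$

For fixed $K$ and $t_0$, (5.1) gives
$$\limsup_{t\to\infty}P_{s(t)-K}(t)\lesssim e^K\|d\|_{L^2(t_0,\infty)}.$$
By Proposition 3.1, the right side tends to zero as $t_0\to\infty$. So $P_{s(t)-K(t)}(t)\to0$ for some $K(t)\to\infty$. By Lemma 5.2, on $\{y>s(t)\}$ we have $u_\perp\to0$ in $L^2\cap L^\infty$ and $u'=(\operatorname{Re}h,\operatorname{Im}h,0)+o_{L^2}(1)$. This proves (5.2) with $u_{\rm rad}=(\operatorname{Re}z,\operatorname{Im}z,0)$.

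**The case $T<\infty$.** By Proposition 4.1, $h(t)$ converges in $L^2$. Since $u_t$ is bounded in $H^{-1}_{\rm loc}$, $u(t)$ has a distributional limit $u^*$. Since $\chi=h+g$ with $g$ bounded in $H^1$, the convergence is strong in $H^1_{\rm loc}$.

By (5.1), $\sup_tP_s(t)\to0$ as $s\to+\infty$. Lemma 5.2 and the convergence of $h$ then give $\sup_t\|u(t)\|_{\mathcal E(y>s)}\to0$ as $s\to+\infty$. Thus $u^*\in\mathcal E$, and $u(t)\to u^*$ in $\mathcal E(y>s)$ for every fixed $s$. So (5.2) holds with $u_{\rm rad}=u^*$ if $s(t)\to-\infty$ slowly enough.

**The decomposition.** By (5.2) and Lemma 5.1, every sequence $t_n\to T$ has a subsequence along which the decomposition holds. Since the energies decouple, $E=4\pi mJ+\pi\|u_{\rm rad}\|_{\mathcal E}^2$. Hence $J$ does not depend on the sequence. Neither do the signs, because $u(t,-\infty)$ is constant.

Define $\sigma_j(t)$ by
$$\pi\|u(t)\|^2_{\mathcal E(y<\sigma_j(t))}=4\pi m\big(j-\tfrac12\big).$$
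Along each of the above subsequences, $\sigma_j(t_n)-\sigma_n^j\to0$. Therefore $|u_\perp(t,\sigma_j(t))|\to1$. For $t$ near $T$, the energy density is thus positive near $\sigma_j(t)$, so $\sigma_j$ is unique and continuous. Let $\alpha_j(t)$ be a continuous argument of $(u_1+iu_2)(t,\sigma_j(t))$. With these parameters, every sequence of times has a subsequence along which the error tends to zero. So the error tends to zero as $t\to T$.

**The remaining assertions.** If $T=\infty$, then $s(t)-\sigma_j(t)\to\infty$ says that $\lambda_j=o(\sqrt t)$.

If $T<\infty$, then $J\ge1$ by Proposition 2.2. Fix $t$ near $T$, and consider $\int\eta'(y-\sigma_j(t))\,u_3(t',y)\,dy$ for $t'\in[t,T)$. At $t'=t$ its modulus is at most $\tanh m+o(1)$. As $t'\to T$, its modulus tends to $1-o(1)$. By (2.7),
$$1\lesssim\lambda_j(t)^{-1}\sqrt{T-t}\,\|d\|_{L^2(t,T)},$$
so $\lambda_j=o(\sqrt{T-t})$. ∎

**Proof of Corollary 3.** If $J\ge1$, then $\inf_ya(t,y)\to-m$, while $a(t,\pm\infty)=m$. By (2.1), $E\ge2\pi\int|a'|\ge8\pi m-o(1)$, a contradiction. So $J=0$, and $T=\infty$ by Theorem 1(b). ∎

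## 6. Global regularity for $m\ge2$

Suppose that $m\ge2$ and $T<\infty$. Let $\sigma=\sigma_J$ and $\alpha=\alpha_J$ be the parameters of the outermost bubble. Then $\sigma(t)\to-\infty$.

After rescaling, we may assume $|u^*_\perp|\le\frac14$ on $(-\infty,0]$. We may also assume $\iota_J=+$. Otherwise, rotate $u$ and its frame by $\pi$ about the first axis. This changes the signs of $a$ and $\phi$ and preserves $\chi,g,h$. The normalization at $+\infty$ is not used again.

**Proposition 6.1.** *Let $t_1$ be sufficiently close to $T$, and let $t_2>t_1$ be the first time with $|\sigma(t_2)-\sigma(t_1)|=1$. Then*
$$\int_{t_1}^{t_2}(d+1)^2dt\gtrsim\frac1{|\sigma(t_1)|}.$$

**Proof of Theorem 2.** Iterate the proposition to obtain $t_1<t_2<\dots<T$ with $|\sigma(t_k)|\le|\sigma(t_1)|+k$. Then
$$\int_0^T(d+1)^2dt\gtrsim\sum_k\frac1{|\sigma(t_1)|+k}=\infty .$$
Since $T<\infty$, this contradicts Proposition 3.1. ∎

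The rest of this section proves Proposition 6.1.

### 6.1. Setup

Let $L=-\sigma(t_1)$, and replace $u$ by $u(e^{-2L}t,y-L)$. Denote the rescaled interval again by $I=[t_1,t_2]$. Then
$$\sigma(t_1)=0,\qquad|\sigma(t_2)|=1,\qquad|\sigma|\le1\text{ on }I,\qquad|I|\le e^{2L}.$$
Put
$$D(t)=d(t)+e^{-L},\qquad\delta^2=\int_ID^2dt .$$
By scaling, we must prove that $\delta^2\gtrsim1/L$. Below, $o(1)$ refers to the limit in which the original $t_1$ tends to $T$. It is uniform on $I$.

Let $y_*=\sigma_{J-1}(t)$, or $y_*=-\infty$ if $J=1$. The decomposition in Theorem 1 holds for $u_\perp$ in $H^1\subset L^\infty$, and $\operatorname{sech}2+\frac14<\frac35$. Hence
$$u_3\ge\tfrac34\ \text{ on }[2,L],\qquad u_3\le-\tfrac34\ \text{ on }(y_*+1,-2]. \tag{6.1}$$
By Lemma 5.1, $u-Q^+_{\sigma,\alpha}=o(1)$ locally uniformly, and $1-u_3\gtrsim1$ on $(y_*,0]$. Also
$$|g^+(0)|\gtrsim1,\qquad\text{and}\qquad|g^-(y_*)|\gtrsim1\ \text{ if }J\ge2. \tag{6.2}$$

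Let $w=(u_1+iu_2)/(1+u_3)$ be the stereographic coordinate. It is bounded on $[0,L]$, and $1/w$ is bounded on $(y_*,0]$. The vector field $\mathbf k-u_3u$ has coordinate $-w$, so
$$|q^-|=\frac{2|w'+mw|}{1+|w|^2}=\frac{2|(1/w)'-m/w|}{1+|1/w|^2}. \tag{6.3}$$
For $c\in\mathbb C\setminus\{0\}$, let $Q_c$ be the bubble with coordinate $ce^{-my}$. Define
$$c(t)=\int\eta'(y)e^{my}w(t,y)\,dy,\qquad Q=Q_{c(t)},\qquad v=u-Q .$$
Then $c=e^{m\sigma+i\alpha}+o(1)$, and $v=o(1)$ locally uniformly. Using (2.7) for the last bound, we have
$$|c|\sim1,\qquad\big||c(t_2)|-|c(t_1)|\big|\gtrsim1,\qquad|\dot c|\lesssim D. \tag{6.4}$$

### 6.2. Control of the remainder

**Lemma 6.2.** *We have $\|e^{-y}v\|_{H^1(0,L)}\lesssim D$. If $m=2$, then also $\|e^yv\|_{H^1(-\infty,0)}\lesssim D$.*

*Proof.* We use the following consequence of Young's inequality. Suppose $f'=-\omega f+F$ on an interval, where $\omega$ is real and bounded, and $\omega\ge\frac12$ outside a set of bounded measure. Then
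$$\|f\|_{H^1}\lesssim|f(\text{left endpoint})|+\|F\|_2.$$
For $f'=\omega f+F$, the same holds with the right endpoint.

*The interval $[0,L]$.* By (2.5), $f=e^{-y}g^-$ satisfies $f'=(a-1)f+O(e^{-y}|h|)$. Here $a\ge\frac32$ on $[2,L]$, by (6.1) and $m\ge2$. Since $|f(L)|\lesssim e^{-L}$, we get $\|e^{-y}q^-\|_{L^2(0,L)}\lesssim D$.

Let $\tilde w=w-ce^{-my}$. By (6.3), $\tilde w'+m\tilde w=O(|q^-|)$. Since $\int\eta'e^{my}\tilde w=0$, this implies $|\tilde w(0)|\lesssim D$. Integrating from the left gives $\|e^{-y}\tilde w\|_{H^1(0,L)}\lesssim D$, which proves the first claim.

*The interval $(-\infty,0]$, for $m=2$.* We first show that
$$e^{y_*}\lesssim d. \tag{6.5}$$
We may assume $J\ge2$. By (2.6) and (6.2), $|g^+(y_*)|\lesssim e^{y_*}d$. Integrate equation (2.5) for $g^+$ from $y_*$ to $0$, using $|a|\le2$. This gives
$$1\lesssim|g^+(0)|\lesssim e^{-2y_*}|g^+(y_*)|+\int_{y_*}^0e^{-2y}|h|\lesssim e^{-y_*}d ,$$
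which is (6.5).

Next, $f=e^yg^-$ satisfies $f'=(a+1)f+O(e^y|h|)$, and $a\le-\frac32$ on $(y_*+1,-2]$. Integrating from the left gives $\|e^yq^-\|_{L^2(y_*,0)}\lesssim e^{y_*}+d\lesssim D$.

By (6.3), the function $f=e^y(1/w-e^{2y}/c)$ satisfies $f'=3f+O(e^y|q^-|)$ on $(y_*,0]$, and $|f(0)|\lesssim D$. Integrating from the right gives $\|e^yv\|_{H^1(y_*,0)}\lesssim D$. On $(-\infty,y_*)$, the bound follows from (6.5) and the energy bound. ∎

We shall use the cutoffs $\zeta_s(y)=1-\eta(y-s+1)$ and the harmonic map equation
$$\mathcal LQ=-\nu Q,\qquad\nu=2m^2|Q_\perp|^2. \tag{6.6}$$

### 6.3. The case $m\ge3$

Consider the renormalized magnetization
$$\mathcal N(t)=\int\zeta_L\big((1-u_3)-\eta\,(1-u\cdot Q)\big)e^{2y}dy .$$
For $y\ge1$, the expression in parentheses equals $u\cdot(Q-\mathbf k)=O(e^{-my})$. Since $m>2$, dominated convergence gives
$$\mathcal N=\int(1-Q_3)e^{2y}dy+o(1)=C_m|c|^{2/m}+o(1),\qquad C_m>0.$$
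By (6.4), $|\mathcal N(t_2)-\mathcal N(t_1)|\gtrsim1$.

To compute $\dot{\mathcal N}$, note that $\mathbf k\cdot(u\times\mathcal Lu)=(\mathbf k\cdot(u\times u'))'$. The vector $v\times v_\perp$ is horizontal, so (6.6) gives, for $y\geq0$,
$$Q\cdot(u\times\mathcal Lu)=Q\cdot(v\times\mathcal Lv)=\big(Q\cdot(v\times v')\big)'+O\big(e^{-my}(|v|^2+|v'|^2)\big).$$
Also $u\cdot Q_t=v\cdot Q_t=O(De^{-my}|v|)$. Therefore
$$\dot{\mathcal N}=\int\zeta_L'\big(\mathbf k\cdot(u\times u')-Q\cdot(v\times v')\big)+O\Big(\int_0^Le^{-my}(|v|^2+|v'|^2)+D\int_0^Le^{(2-m)y}|v|\Big).$$
On the support of $\zeta_L'$, both $Q-\mathbf k$ and $Q'$ are $O(e^{-mL})$. So the first integral is $O(e^{-mL})=O(D^2)$. By Lemma 6.2 and Cauchy–Schwarz, the other terms are $O(\sqrt L\,D^2)$.

Integrating over $I$ gives $1\lesssim\sqrt L\,\delta^2$, which is more than we need.

### 6.4. The case $m=2$

If $|I|\le e^2$, then (6.4) gives $1\lesssim\delta$. So assume that $S:=\frac12\log|I|$ lies in $[1,L]$. We may also assume $\delta\sqrt L\le1$.

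**Step 1: the modulation equation.** Write $c=c_1+ic_2$ and $Z_k=\partial Q_c/\partial c_k$. The two fields are orthogonal and have equal length. The field $Z_k\times Q$ equals the other one, up to a fixed sign. Direct computation gives
$$|Z_k|+|Z_k'|\lesssim e^{-2|y|},\qquad|\partial_cZ_k|\lesssim\min(e^{2y},e^{-4y}),\qquad\int|Z_k|^2e^{2y}dy=\frac\pi{2|c|}. \tag{6.7}$$

Let $Z$ be either field, and put $\tilde Z=Z\times Q$. By (6.6),
$$Z\cdot(u\times\mathcal Lu)=\tilde Z\cdot(\mathcal L+\nu)v+Z\cdot(v\times\mathcal Lv).$$
Differentiating (6.6) in $c$ shows that $(\mathcal L+\nu)\tilde Z$ is a multiple of $Q$ of size $O(e^{-4|y|})$. Also $Q\cdot v=-\frac12|v|^2$. Hence
$$Z\cdot(u\times\mathcal Lu)=\big(\tilde Z\cdot v'-\tilde Z'\cdot v+Z\cdot(v\times v')\big)'+O\big(e^{-2|y|}(|v|^2+|v'|^2)\big). \tag{6.8}$$

For $0\le s\le S$, define
$$b_s(t)=\int\zeta_s\,(Z_1\cdot v+iZ_2\cdot v)\,e^{2y}dy .$$
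By Lemma 6.2, (6.7) and (6.8), the three contributions to $\dot b_S$ are as follows:

- The term with $u_t$ is $O(D^2+e^{-S}D)$.
- The term with $\partial_tZ_k$ is $O(D^2)$.
- The term with $Q_t$ is $-\frac{\pi}{2|c|}\dot c+O(e^{-2S}D)$.

Thus
$$\dot c+\tfrac2\pi|c|\,\dot b_S=O(D^2+e^{-S}D). \tag{6.9}$$
As in [3], the driving term in this equation has no useful bound in $L^1_t$. We remove it one spatial scale at a time.

**Step 2: decomposition by scale.** Put $\rho_s=b_0$ for $-1\le s\le0$, and $\rho_s=\partial_sb_s$ for $0<s\le S$. Then $b_S=\int_{-1}^S\rho_s\,ds$. Put $D_s=D$ for $s\le0$, and
$$D_s=e^{-s}\big(\|v\|_{L^2(s-1,s)}+\|h\|_{L^2(s-1,s)}+D\big)\quad\text{for }s>0.$$
The function $\partial_s\zeta_s$ is supported in $[s-1,s]$. So Lemma 6.2, (2.7), (6.4) and (6.7) give
$$\int_{-1}^SD_s^2\,ds\lesssim D^2,\qquad|\rho_s|\lesssim e^sD_s,\qquad|\dot\rho_s|\lesssim e^{-s}D_s. \tag{6.10}$$
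Since $e^{2s}\le|I|$,
$$\sup_I|\rho_s|^2\le\frac1{|I|}\int_I|\rho_s|^2dt+2\int_I|\rho_s||\dot\rho_s|\,dt\lesssim\int_ID_s^2\,dt .$$
By Cauchy–Schwarz in $s$,
$$\int_{-1}^S\sup_I|\rho_s|\,ds\lesssim\delta\sqrt L\le1. \tag{6.11}$$

**Step 3: a normal form.** At each time $t$, define $c^{(s)}$ for $s\in[-1,S]$ by
$$\partial_sc^{(s)}=\tfrac2\pi|c^{(s)}|\rho_s,\qquad c^{(-1)}=c .$$
By (6.11), $|c^{(s)}|\sim1$ and $|c^{(S)}-c|\lesssim\delta\sqrt L$. Set
$$\Gamma_s=\int_s^S\dot\rho_{s'}\,ds',\qquad\varepsilon_s=\dot c^{(s)}+\tfrac2\pi|c^{(s)}|\Gamma_s .$$
Then $\varepsilon_{-1}$ is the left side of (6.9), and $\varepsilon_S=\dot c^{(S)}$.

In $\partial_s\varepsilon_s$, the two terms containing $\dot\rho_s$ cancel. What remains is
$$\partial_s\varepsilon_s=\tfrac2\pi\big(\rho_s\,\partial_t|c^{(s)}|+\Gamma_s\,\partial_s|c^{(s)}|\big)=O\big(|\rho_s|(|\varepsilon_s|+|\Gamma_s|)\big).$$
By (6.10) and Young's inequality,
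$$\int_{-1}^S|\rho_s||\Gamma_s|\,ds\lesssim\iint_{s<s'}e^{s-s'}D_sD_{s'}\,ds\,ds'\lesssim D^2 .$$
Gronwall's inequality in $s$, with (6.9) and (6.11), now gives $|\dot c^{(S)}|\lesssim D^2+e^{-S}D$. Since $e^{-S}|I|^{1/2}=1$, integration over $I$ yields
$$|c^{(S)}(t_2)-c^{(S)}(t_1)|\lesssim\delta^2+\delta.$$
Combining this with (6.4), we obtain
$$1\lesssim|c(t_2)-c(t_1)|\lesssim\delta\sqrt L .$$
This proves Proposition 6.1, and with it Theorem 2. ∎
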